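\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\ol}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Birational actions of lattices]{Rigidity of birational actions of non-uniform higher rank lattices in arbitrary dimension}
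\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the primitive birational actions of $SL(n,\ZZ)$, $n\geq3$, and of the other non-uniform lattices in higher rank simple Lie groups, on complex varieties of any dimension. Up to finite index and birational conjugacy, such an action is by translations on a homogeneous space, or by affine maps on a finite quotient of an abelian variety or an algebraic torus. Every action without invariant rational functions has a factor of one of these kinds. The proof combines a zero estimate for maps of polynomial degree growth, $p$-adic interpolation, and the trichotomy theorem for differential fields.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected, simply connected, almost $\QQ$-simple algebraic group which is isotropic over $\QQ$ and has real rank at least $2$. Let $\Gamma\subset G(\QQ)$ be an arithmetic subgroup with property FW, that is, all its actions on CAT(0) cube complexes have fixed points. Property (T) implies FW. So, up to commensurability and finite center, every non-uniform lattice in a simple Lie group of real rank at least $2$ is such a group. So is $SL(2,\ZZ[\sqrt2])$ \cite{Co1}.

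A \emph{birational action} on an irreducible complex variety $X$ is a homomorphism $\Gamma\to\Bir(X)$. A \emph{factor} is a birational action on a variety $Y$ of positive dimension, together with a dominant equivariant rational map $X\dashrightarrow Y$. The action is \emph{primitive} if no finite index subgroup has a factor with $\dim Y<\dim X$. It is \emph{homogeneous} if it is birationally conjugate to the action by left translations on $G(\CC)/R$, for an algebraic subgroup $R$. It is \emph{Kummer} if it is birationally conjugate to an action on $A/\Phi$ by maps which lift to affine automorphisms of $A$ normalizing $\Phi$. Here $A$ is an abelian variety or a torus $(\CC^*)^r$, and $\Phi$ is a finite group of affine automorphisms of $A$.

Zimmer's program predicts that actions of higher rank lattices are built from algebraic models. Cantat and Zeghib \cite{CZ} confirmed this for holomorphic actions on compact K\"ahler manifolds whose dimension exceeds the real rank by at most one. Birational actions on surfaces were treated by D\'eserti \cite{De}, Cantat \cite{Ca1} and, for all higher rank lattices, Zhao \cite{Zh}. Cantat and Xie \cite{CX} proved that a faithful birational action of $SL(n,\ZZ)$ forces $\dim X\geq n-1$, and that $X$ is rational in case of equality. In arbitrary dimension, work of Cantat and Cornulier \cite{CC}, Cornulier \cite{Co2}, and Lonjou and Urech \cite{LU} shows that $\Gamma$ acts by automorphisms on some quasi-projective model of $X$. This does not identify the model or the action.

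\begin{example}
The action of $SL(n,\ZZ)$ on $\PP^{n-1}$ is homogeneous. Its monomial action on $(\CC^*)^n$ is Kummer, as are its actions on $E^n$ and $E^n/\{\pm1\}$ for an elliptic curve $E$. Other integral representations give examples of both kinds in arbitrarily large dimension. The diagonal action on $\PP^{n-1}\times E^n$ has a factor of each kind.
\end{example}

In this paper we show that these two constructions account for all primitive actions. No relation between the dimension and the rank is assumed, and no invariant measure, volume form or geometric structure.

\subsection{The main results}

\begin{theorem}\label{th:1}
Every primitive birational action of $\Gamma$ with infinite image is homogeneous or Kummer on a finite index subgroup.
\end{theorem}

In particular, if $X$ is not unirational, such an action exists only when $X$ is birational to a finite quotient of an abelian variety. Theorem \ref{th:1} follows from a statement about general actions.

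\begin{theorem}\label{th:2}
Let $\Gamma$ act birationally on $X$, with $\dim X>0$ and $\CC(X)^\Gamma=\CC$. Then a finite index subgroup of $\Gamma$ has a factor which is homogeneous or Kummer.
\end{theorem}

\begin{remark}
The hypothesis $\CC(X)^\Gamma=\CC$ passes to finite index subgroups. For any action with infinite image, Theorem \ref{th:2} applies to a component of the geometric generic fiber over $\CC(X)^\Gamma$, since the algebraic closure of this field is isomorphic to $\CC$. We do not describe how an imprimitive action sits over its factor. Uniform lattices are not covered, because the proof starts from a unipotent element.
\end{remark}

\subsection{Degree growth and differential fields}
The proof of Theorem \ref{th:2} rests on two results in which no lattice appears. We state them here and prove them in Sections \ref{sec:4} and \ref{sec:5}.

For any group $\Gamma$, a \emph{$\Gamma$-extension} is a finitely generated regular extension $M/K$ of fields containing $\CC$, with a $\CC$-linear action of $\Gamma$ on $M$ which preserves $K$. The action on $K$ may be nontrivial. Bars denote algebraic closures, and $\tG$ is the group of all extensions of elements of $\Gamma$ to $\ol M$.

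A transcendence basis $t=(t_1,\dots,t_e)$ of $M/K$ defines a height $h=h_t$ on $\ol M$. If $\pi:W\to\PP^e_{\ol K}$ is the normalization in a finite extension of $\ol K(t)$ containing $\varphi$, and $(\varphi)_\infty$ is the polar divisor, then
\[
h_t(\varphi)=\deg_t(\varphi)_\infty,\qquad \deg_tD=D\cdot\pi^*\mathcal O(1)^{e-1}/\deg\pi .
\]
Conjugates over $M$ have the same height, so $h(\gamma\varphi)$ is well defined for $\gamma\in\Gamma$.

\begin{definition}
Fix $u\in\Gamma$. An element $\varphi\in\ol M$ is \emph{tame} if the sequence $h(u^n\gamma\varphi)$, $n\in\ZZ$, is bounded for each $\gamma\in\Gamma$. A \emph{tame function} is a tame element outside $\ol K$. When $\Gamma$ is replaced by a finite index subgroup, $u$ is replaced by a power.

The extension $M/K$ is \emph{toral} if there is a $\tG$-stable finite extension $M'$ of $M\ol K$ with one of the following properties:
\begin{enumerate}
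\item the Albanese variety of $M'/\ol K$ is nonzero;
\item $M'^*/\ol K^*$ contains a nonzero finitely generated $\tG$-stable subgroup.
\end{enumerate}
\end{definition}

Stability under a finite index subgroup of $\tG$ is enough here: take the field, or the group, generated by the finitely many conjugates.

We say that $f\in\Bir(X)$ has \emph{polynomial growth} if $h(\varphi\circ f^n)$ is bounded by a polynomial in $|n|$ for each $\varphi\in\CC(X)$. Equivalently, the degrees of the maps $f^n$ with respect to a polarization are polynomially bounded.

\begin{theorem}\label{th:3}
If $\dim X>0$ and $f\in\Bir(X)$ has polynomial growth, then some iterate of $f\times f$ fixes a nonconstant rational function on $X\times X$.
\end{theorem}

The meaning of this conclusion for $f$ itself is explained in \cite{BeMS}.

\begin{theorem}\label{th:4}
Let $M/K$ be a $\Gamma$-extension. Let $\delta$ be a derivation of $M$ which commutes with $\Gamma$, preserves $K$, and has field of constants $\CC$. Suppose that $u$ fixes an element of $M\setminus K$. Then $M/K$ is toral, or it has a tame function for some finite index subgroup of $\Gamma$.
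\end{theorem}

We apply Theorem \ref{th:3} to a unipotent element of the lattice. The $p$-adic method of \cite{CX} turns the resulting invariant function into an analytic function on an open subgroup of $G(\QQ_p)$. We show that its translates and all their derivatives generate a field of finite transcendence degree, to which Theorem \ref{th:4} applies. Tame functions lead to homogeneous factors, and toral extensions to Kummer factors.

\subsection{Proof of Theorem \ref{th:1}}
We use the following theorem of Ueno and Iitaka \cite{Ue,Ii}.

\smallskip\noindent
(U) \emph{Let $V$ be an irreducible closed subvariety of an abelian variety or torus $A$, and let $B$ be the identity component of its group of translations. Then $V/B$ is of logarithmic general type. Hence the affine automorphisms of $A$ preserving $V$ act on $V/B$ through a finite group.}
\smallskip

If $V$ is a divisor, these automorphisms act on $A/B$ through a finite group as well. Indeed, either $A/B$ is a curve, or $V/B$ lies in no translate of a proper subgroup.

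A primitive action with infinite image has no nonconstant invariant function. After passing to a finite index subgroup, Theorem \ref{th:2} gives a factor $X\dashrightarrow Y$, which is generically finite by primitivity.

Suppose $Y=G(\CC)/R$. The normalization of $Y$ in $\CC(X)$ has a $\Gamma$-invariant branch locus. This locus is empty, since $\Gamma$ is Zariski dense in $G$. As $G(\CC)$ is simply connected, the normalization is of the form $G(\CC)/R'$. The given action on it differs from left translation by a homomorphism to the finite deck group. So the two agree on a finite index subgroup.

Suppose $Y=A/\Phi$, and let $X_1$ be a dominant component of $X\times_YA$. An extension $\Gamma_1$ of $\Gamma$ by a finite group $\Phi_1$ acts on $X_1$, compatibly with affine maps of $A$, and $X$ is birational to $X_1/\Phi_1$. Finite index subgroups of $\Gamma_1$ have no nonconstant invariant function on $A$. By (U) they preserve no divisor of $A$. By purity of the branch locus, the normalization $A_1$ of $A$ in $\CC(X_1)$ is \'etale over $A$. Thus $A_1$ is an abelian variety or a torus. The group $\Gamma_1$ acts on it by automorphisms, and these are affine. \qed

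\section{Tame functions and toral extensions}

\subsection{Preliminaries on heights}
We use the following standard properties of heights over function fields.
\begin{itemize}
\item[(H1)] The height of a sum, product or quotient is at most the sum of the heights. The heights of the roots of a monic polynomial are bounded in terms of its degree and the heights of its coefficients.
\item[(H2)] Heights attached to two transcendence bases agree up to a bounded factor. Hence a height of $M/K$ restricts, up to such a factor, to a height of any intermediate extension of $K$. Also $h_t(\gamma\varphi)=h_{\gamma^{-1}t}(\varphi)\leq C_\gamma h_t(\varphi)$.
\item[(H3)] If $K\subset K_1\subset M$, a set of bounded height over $K$ has bounded height over $K_1$.
\item[(H4)] A subset of $M$ has bounded height if and only if its elements are rational expressions of bounded degree, with coefficients in $K$, in a fixed finite set of generators.
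\end{itemize}
Thus the tame elements of $M$ form a $\Gamma$-stable subfield which is algebraically closed in $M$. Its algebraic closure is the set of tame elements of $\ol M$.

\begin{lemma}\label{le:base}
Suppose that $M/\CC$ has no tame function and that $\Gamma$ acts on an extension $K$ of $\CC$. Let $MK$ be the fraction field of $M\otimes_\CC K$. Then $MK/K$ has no tame function.
\end{lemma}

\begin{proof}
Let $\varphi\in MK\setminus K$ be tame. View it as a rational function on $X\times T$, where $M=\CC(X)$ and $\CC(T)\subset K$. Its restriction $\varphi_0$ to a general slice $X\times\{s\}$ is nonconstant. Specialization does not increase the degree of the polar divisor, so $h_t(\varphi_0)\leq h_t(\varphi)$ for every transcendence basis $t$ of $M/\CC$. Applying this to the bases $\gamma^{-1}t$ shows that $\varphi_0$ is tame.
\end{proof}

\begin{lemma}\label{le:indep}
Let $M_1$ and $K_1$ be $\Gamma$-stable intermediate fields of a $\Gamma$-extension of $K$. Suppose that $M_1/K$ has no tame function and that every element of $K_1$ is tame over $K$. Then $M_1$ and $K_1$ are algebraically independent over $K$.
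\end{lemma}

\begin{proof}
Otherwise choose $s_1,\dots,s_r\in K_1$ which are independent over $K$ and dependent over $M_1$, with $r$ minimal. Let $P$ be the irreducible relation among them over $M_1$, normalized to have one coefficient equal to $1$. Some coefficient $\varphi$ of $P$ is not in $K$.

Let $Z\to X$ be a model of $M_1\subset M_1K_1$ over $K$. For $g\in\Gamma$, the image of the map $Z\dashrightarrow X\times\PP^r$ given by $gs_1,\dots,gs_r$ is the hypersurface $gP=0$. If $g=u^n\gamma$ with $\gamma$ fixed, these maps have bounded degree, and so do their images. Hence the coefficients of $gP$ have bounded height. So $\varphi$ is tame, a contradiction.
\end{proof}

\subsection{Descent of toral extensions}

\begin{lemma}\label{le:desc1}
Suppose that $M/K$ has no tame function and that $\Gamma$ acts compatibly on a regular extension $K'$ of $K$. Let $MK'$ be the fraction field of $M\otimes_KK'$. If $MK'/K'$ is toral, then so is $M/K$.
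\end{lemma}

\begin{proof}
Let $X$ be a smooth projective model of $M\ol K/\ol K$. Call a prime divisor of $X_{\ol{K'}}$ \emph{moving} if it is not defined over $\ol K$. Moving divisors are the height one primes of $M\ol K\otimes_{\ol K}\ol{K'}$. So they do not depend on $X$, and the group permutes them.

We claim that no moving divisor $D$ has a finite orbit. The divisor $D$ is defined over a finite extension $K_1$ of a purely transcendental field $\ol K(s_1,\dots,s_r)$. It lies over the zero set of an irreducible polynomial $P\in M\ol K[s_1,\dots,s_r]$. Normalize one coefficient of $P$ to be $1$; then some coefficient $\varphi$ is not in $\ol K$. By the Gauss lemma, the degree of the zero set of $P$ is the height of its coefficient vector. Therefore
\[
h_t(\varphi)\leq[K_1:\ol K(s_1,\dots,s_r)]\deg_tD
\]
for every transcendence basis $t$ of $M/K$. If $D$ has a finite orbit, the numbers $\deg_{g^{-1}t}D=\deg_t(gD)$ are bounded. Then $\varphi$ is tame. This proves the claim.

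Let $M'$ witness that $MK'/K'$ is toral. The moving components of its branch divisor form a finite invariant set, so there are none. Thus $M'$ comes from an \'etale cover of an open set defined over $\ol K$. In characteristic zero, such covers are unchanged by extension of an algebraically closed base field. Hence $M'=M_1\ol{K'}$, where $M_1$ is the algebraic closure of $M$ in $M'$. The field $M_1$ is finite over $M\ol K$ and $\tG$-stable.

If $M'/\ol{K'}$ has a nonzero Albanese variety, so does $M_1/\ol K$. Otherwise let $\Lambda\subset M'^*/\ol{K'}^*$ be a nonzero finitely generated stable subgroup. The moving components of the divisors of its elements form a finite invariant set, which is again empty. A divisor defined over $\ol K$ which is principal over $\ol{K'}$ is principal over $\ol K$. So $\Lambda\subset M_1^*/\ol K^*$.
\end{proof}

\begin{lemma}\label{le:desc2}
Suppose that $M/K$ is toral and has no tame function. Let $M_1$ be a $\Gamma$-stable intermediate field such that every $\Gamma$-orbit in $M$ has bounded height over $M_1$. Then $M_1/K$ is toral.
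\end{lemma}

\begin{proof}
Let $M'$ be a witness for $M/K$, and let $M_1'$ be the algebraic closure of $M_1$ in $M'$. We show that $M_1'$ is a witness for $M_1/K$. It is stable under the group $\tG$ of $M$, whose image has finite index in the corresponding group of $M_1$. By (H1), all orbits in $M'$ have bounded height over $M_1'$.

Suppose first that $\Lambda\subset M'^*/\ol K^*$ is nonzero, finitely generated and stable. If $\Lambda$ meets $M_1'^*/\ol K^*$ nontrivially, we are done. If not, $\Lambda$ embeds in the divisor group of a normal projective model of $M'/M_1'$. Its subsets of bounded height over $M_1'$ are then finite. So all orbits in $\Lambda$ are finite, and $M/K$ has a tame function. This is a contradiction.

Suppose next that the Albanese variety $A$ of $M'/\ol K$ is nonzero, but that of $M_1'/\ol K$ is zero. Let $V$ be a smooth projective model of the geometric generic fiber of $M'/M_1'$. The differences of points in the image of $V$ generate an abelian subvariety of $A$, which is defined over $\ol K$. The Albanese map modulo this subvariety is defined over $M_1'$, so the subvariety is all of $A$. By the Lefschetz theorem, a general complete intersection curve $Z\subset V$ also generates $A$. Hence every nonzero nef class of $A$ has positive degree on $Z$.

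Let $\lambda$ be very ample on $A$, and let $\lambda_g$ be its transform under $g\in\tG$. The degrees of the $\lambda_g$ on $Z$ are bounded, because orbits have bounded height over $M_1'$. So the $\lambda_g$ fall into finitely many numerical classes. Ratios of sections of $\lambda$ are then tame over $K$, again a contradiction.
\end{proof}

\begin{lemma}\label{le:kummer}
If $\CC(X)/\CC$ is toral and $\CC(X)^\Gamma=\CC$, then the action on $X$ has a Kummer factor.
\end{lemma}

\begin{proof}
A witness $M'=\CC(X')$ is Galois over $\CC(X)$, with group $\Phi$. An extension $\Gamma_1$ of $\Gamma$ by $\Phi$ acts on $X'$. We obtain a nonconstant map $X'\dashrightarrow A$, equivariant for an affine action of $\Gamma_1$: either the Albanese map, or the map to a torus given by representatives of a basis of the stable subgroup of $M'^*/\CC^*$. Let $V$ be the closure of its image. Finite index subgroups of $\Gamma_1$ have no nonconstant invariant function on $V$. So, by (U), $V$ is a translate of a connected subgroup. The required factor is $X\dashrightarrow V/\Phi$.
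\end{proof}

\section{Proof of Theorem \ref{th:2}}

In this section $\Gamma$ is the lattice of the introduction, $\g$ is the Lie algebra of $G$, and $u\in\Gamma$ is a nontrivial unipotent element. We use three known facts.
\begin{enumerate}
\item The word length of $u^n$ is $O(\log|n|)$ \cite{LMR}. By (H2), $u$ has polynomial growth in every birational action of $\Gamma$.
\item The congruence kernel of $G$ is finite. For isotropic groups of higher rank this is due to Bass--Milnor--Serre, Serre, Raghunathan and others; see \cite{PR}.
\item Every complex linear representation of a finite index subgroup of $\Gamma$ agrees, on a further finite index subgroup, with a rational representation of $G$ \cite{BMS,Ma}.
\end{enumerate}

\subsection{$p$-adic interpolation}
The next lemma is the $p$-adic method of Cantat and Xie \cite{CX}. Here \emph{analytic} means given by power series whose coefficients tend to zero.

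\begin{lemma}\label{le:padic}
Let $\Gamma$ act birationally on $Y$. After passing to a finite index subgroup, there are a prime $p$, an identification $\CC\simeq\ol\QQ_p$, and an affine model $Y_0$ of $Y$ over $\QQ_p$ with the following properties. There is a $\Gamma$-invariant open polydisc $\mathcal D\subset Y_0(\QQ_p)$ on which regular functions are analytic. The action on $\mathcal D$ extends to an analytic action of a compact open subgroup $\mathcal G=\exp(p^r\g(\ZZ_p))$ of $G(\QQ_p)$ containing $\Gamma$.
\end{lemma}

\begin{proof}
A group of birational maps with property FW acts by automorphisms on some model \cite{Co2,LU}, which we may take smooth. The model, the action and a point $y$ are defined over a finitely generated ring. By Lech's theorem this ring embeds in $\ZZ_p$ for some odd prime $p$. A finite index subgroup fixes $y$ modulo $p^2$ and has trivial differential at $y$ modulo $p$. After rescaling, it acts on the residue disc $\mathcal D$ of $y$ by analytic maps congruent to the identity modulo $p$.

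Each such map $g$ lies in an analytic flow $(g^t)_{t\in\ZZ_p}$ \cite{Po}. So the closure of the image of our subgroup is a torsion-free pro-$p$ group. By (2) and strong approximation, a further finite index subgroup has profinite completion $\prod_q\mathcal G_q$, with $\mathcal G_q$ compact and open in $G(\QQ_q)$. For $q\neq p$ the image of $\mathcal G_q$ is finite, hence trivial. So the action extends continuously to $\mathcal G_p$. For large $r$, coordinates of the second kind form an analytic chart of $\mathcal G\subset\mathcal G_p$. In these coordinates the action is a composition of analytic flows.
\end{proof}

\begin{proposition}\label{po:hom}
If $\CC(X)^\Gamma=\CC$ and $\CC(X)/\CC$ has a tame function, then a finite index subgroup has a homogeneous factor.
\end{proposition}

\begin{proof}
The field of tame elements defines a factor $Y$ on which the powers of $u$ have bounded degree. Apply Lemma \ref{le:padic} to $Y$. Since $G$ is almost $\QQ$-simple, there are conjugates $u_1,\dots,u_m\in\Gamma$ of $u$ whose logarithms form a basis of $\g$. The products $u_1^{t_1}\cdots u_m^{t_m}$ with $t_i\in\ZZ_p$ fill a neighborhood of $1$ in $\mathcal G$. So they include a finite index subgroup $\Gamma'$ of $\Gamma$.

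Let $z$ be a coordinate function on $Y_0$. For $n\in\ZZ$ write $z\circ u_i^n=P_n/Q_n$, where $P_n$ and $Q_n$ lie in a fixed finite dimensional $\QQ_p$-space of regular functions, and $Q_n$ has supremum norm $1$ on $\mathcal D$. By compactness, $z\circ u_i^t$ has the same form for all $t\in\ZZ_p$. Composing $m$ such maps, we see that $\Gamma'$ has bounded degree.

By Weil's regularization theorem (see \cite{Ca2}), a finite index subgroup is then Zariski dense in a connected algebraic group $H$ acting on a model of $Y$. By (3) this subgroup has finite abelianization, so $H$ is linear. By (3) again, the action extends, on a finite index subgroup, to an algebraic action of $G(\CC)$. There are no nonconstant invariant functions, so Rosenlicht's theorem gives an open orbit.
\end{proof}

\subsection{The case without tame functions}
From now on we assume that $\CC(X)/\CC$ has no tame function for any finite index subgroup. By Lemma \ref{le:kummer}, it suffices to prove that $\CC(X)/\CC$ is toral for some finite index subgroup.

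\medskip\noindent\emph{Step 1: functions on $\mathcal G$.}
Let $L=\CC(X\times X)$, and let $L_1,L_2\subset L$ be the function fields of the two factors. A tame element of $L/\CC$ is tame over $L_1$ and over $L_2$, by (H3). By Lemma \ref{le:base} it lies in $L_1\cap L_2=\CC$. So, for every finite index subgroup, $L/\CC$ has no tame function, and in particular no nonconstant invariant function.

Apply Lemma \ref{le:padic} to $X\times X$. Choose $z\in\mathcal D$ generic over a countable field of definition of the action. Its orbit is Zariski dense, because there are no invariant functions (see (A) in Section \ref{sec:4}). Therefore
\[
\psi\longmapsto\bigl(g\mapsto\psi(gz)\bigr)
\]
embeds $L$ in the fraction field $\mathcal M$ of the ring of analytic functions on $\mathcal G$, with scalars extended to $\ol\QQ_p\simeq\CC$. The group $\Gamma$ acts on $\mathcal M$ by left translations, extending its action on $L$. Differentiating left translations gives derivations $\partial_v$ of $\mathcal M$, for $v\in\g$. Their common constants are $\CC$, and
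\[
\gamma\partial_v\gamma^{-1}=\partial_{\Ad(\gamma)v}.
\]

By Theorem \ref{th:3}, after replacing $u$ by a power, there is $\varphi\in L\setminus\CC$ with $u\varphi=\varphi$. Then $\partial_{\log u}\varphi=0$. Let $E\subset L$ be the field generated over $\CC$ by $\Gamma\varphi$. It is generated by finitely many translates $\varphi_1,\dots,\varphi_r$. Each $\varphi_i$ is killed by $\partial_{v_i}$ for some nonzero $v_i\in\g(\QQ)$.

\medskip\noindent\emph{Step 2: the derivatives generate a finitely generated field.}
Let $E_j\subset\mathcal M$ be generated by the derivatives of order at most $j$ of the elements of $E$, and put $E_\infty=\bigcup_jE_j$. Let $\Omega_j$ be the $E_\infty$-span of $dE_j$ in the space of K\"ahler differentials of $E_\infty/\CC$. The Lie derivative along $\partial_v$ maps $\Omega_j$ to $\Omega_{j+1}$. On $\bigoplus_j\Omega_j/\Omega_{j-1}$ these operators are $E_\infty$-linear and commute. So this graded space is a module over $E_\infty\otimes\mathrm{Sym}\,\g$, generated by $\Omega_0$.

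For each $\gamma\in\Gamma$, the elements $d(\gamma\varphi_i)$ span $\Omega_0$, and $\Ad(\gamma)v_i$ kills $d(\gamma\varphi_i)$. Hence the whole module is annihilated by all the polynomials
\[
P_\gamma=\prod_{i=1}^r\Ad(\gamma)v_i\in\mathrm{Sym}\,\g,\qquad\gamma\in\Gamma.
\]
Let $\xi\in\g_\CC^*$ be a common zero of the $P_\gamma$. By Zariski density, the orbit $G(\CC)\xi$ lies in the union of the hyperplanes $v_i^\perp$. Being irreducible, it lies in one of them. But the orbit of $v_i$ spans a nonzero ideal defined over $\QQ$, that is, all of $\g_\CC$. So $\xi=0$.

By the Nullstellensatz, $\mathrm{Sym}^j\g$ acts by zero for some $j\geq1$. Then $\Omega_j=\Omega_{j-1}$, so $E_j$ is algebraic over $E_{j-1}$. Each $\partial_v$ maps $E_{j-1}$ into $E_j$, and therefore preserves $E_j$. Thus $E_\infty=E_j$.

This field is generated by the derivatives of order at most $j$ of the $\varphi_i$. By the chain rule, any $\gamma\in\Gamma$ maps each generator to a polynomial of degree at most $j$ in the generators, with coefficients in $E$. By (H4),
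\begin{equation}\label{eq:bounded}
\text{every $\Gamma$-orbit in $E_\infty$ has bounded height over $E$.}
\end{equation}

\medskip\noindent\emph{Step 3: a derivation commuting with $\Gamma$.}
Let $w_1,\dots,w_m$ be a basis of $\g$. Take indeterminates $a_i^{(n)}$, for $1\leq i\leq m$ and $n\geq0$, and put
\[
K_0=\CC(a_i^{(n)}),\qquad M=E_\infty(a_i^{(n)}).
\]
Let $\Gamma$ act linearly on the indeterminates, so that each tensor $\sum_ia_i^{(n)}\otimes w_i$ is invariant. Define a derivation $\delta$ of $M$ by
\[
\delta a_i^{(n)}=a_i^{(n+1)},\qquad \delta|_{E_\infty}=\sum_ia_i^{(0)}\partial_{w_i}.
\]
It commutes with $\Gamma$. If $\psi$ depends on $a_i^{(n)}$, with $n$ maximal, then $\delta\psi$ depends on $a_i^{(n+1)}$. So a constant of $\delta$ lies in $E_\infty$ and is killed by every $\partial_{w_i}$. Hence the field of constants is $\CC$.

\medskip\noindent\emph{Step 4: removing the tame part.}
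Let $K_{i+1}$ be the field of tame elements of $M/K_i$. It is $\Gamma$-stable and algebraically closed in $M$. It is also $\delta$-stable, by induction: $\delta$ commutes with $\Gamma$, and by (H4) it preserves boundedness of height over $K_i$. Since $M/K_0$ has finite transcendence degree, the $K_i$ stabilize at a field $K$.

By (H3), passing to a finite index subgroup can only enlarge $K$. Pass to one for which the transcendence degree of $K/K_0$ is maximal. Then $M/K$ has no tame function for any finite index subgroup.

The fields $E$ and $K_0$ are independent over $\CC$. If $E$ and $K_i$ are independent, then $EK_i/K_i$ has no tame function by Lemma \ref{le:base}. So $E$ and $K_{i+1}$ are independent by Lemma \ref{le:indep}. Hence $E$ and $K$ are independent, and in particular $\varphi\notin K$. Theorem \ref{th:4} shows that $M/K$ is toral.

\medskip\noindent\emph{Step 5: descent to $X$.}
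By \eqref{eq:bounded} and Lemma \ref{le:desc2}, $EK/K$ is toral. By Lemma \ref{le:desc1}, so is $E/\CC$. Taking the compositum of a witness with $L$, we see that $L/\CC$ is toral.

A witness for $L/\CC$ carries a nonconstant map to an abelian variety, or a nonzero finitely generated stable group of functions modulo constants. Since $\ol{L_1}\cap\ol{L_2}=\CC$, this map or group remains nonconstant over $\ol{L_i}$ for some $i$. So $L/L_i$ is toral. A last application of Lemma \ref{le:desc1} shows that $\CC(X)/\CC$ is toral. \qed

\section{Proof of Theorem \ref{th:3}}\label{sec:4}

\subsection{Basic settings}
Let $d=\dim X$. We argue by induction on $d$, and suppose that no iterate of $f\times f$ has a nonconstant invariant function. The same then holds for $f$. In particular $f$ has infinite order, so $X$ is not of general type. Polynomial growth passes to invariant subfields. So, by induction, $f$ preserves no subfield of $\CC(X)$ of transcendence degree strictly between $0$ and $d$.

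A \emph{model} is a smooth projective variety birational to $X$. A \emph{class} is a $\QQ$-line bundle on a model, identified with its pullbacks to higher models. The map $f$ acts on classes, preserving nefness and intersection numbers. We write $B\leq B'$ if $B'-B$ is pseudo-effective. For $B$ nef and $A$ nef and big, Siu's inequality \cite[Theorem 2.2.15]{La} gives
\begin{equation}\label{eq:siu}
B\leq d\,\frac{B\cdot A^{d-1}}{A^d}\,A .
\end{equation}
If $T$ and $B$ are classes, neither $\vol(K_Y+T)$ nor the relation $B\leq K_Y+T$ depends on the model $Y$ on which they are defined. In such expressions we write $K$ for $K_Y$.

Let $\UU$ be an algebraically closed field of countably infinite transcendence degree over $\CC$. A $\UU$-point of a complex variety is \emph{generic} if it lies on no proper subvariety defined over $\CC$. Birational maps are local isomorphisms at generic points, and all generic points are conjugate over $\CC$. We need three facts.

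\smallskip\noindent
(A) \emph{If a group of birational maps has no nonconstant invariant function, the orbit of a generic point is Zariski dense over $\UU$.} This is Artin's lemma: if functions $\psi_i$ are linearly independent over the fixed field, then the families $(\psi_i\circ g)_g$ are linearly independent over the whole function field.

\smallskip\noindent
(S) For $B$ nef, let $\eps(B)=\inf B\cdot Z/\mult_xZ$, taken over the curves $Z$ defined over $\UU$ through a generic point $x$. Then $B-\eps(B)E$ is nef on the blow-up of $x$, where $E$ is the exceptional divisor. Also $B^{\dim V}\cdot V\geq\eps(B)^{\dim V}$ for every subvariety $V$ containing a generic point \cite[Section 5.1]{La}.

\smallskip\noindent
(D) Derivations of $\UU/\CC$ act on $H^0(B)\otimes\UU$ through the coefficients. \emph{At a generic point $x$, each derivation lowers the multiplicity of a section by at most one, and $\mult_x\sigma$ is the least order of a derivative of $\sigma$ which does not vanish at $x$.} To see this, expand $\sigma=\sum c_\alpha(z-z(x))^\alpha$ in \'etale coordinates $z$, and note that the values $\partial(z_i(x))$ can be prescribed freely. This is the differentiation lemma of Ein, K\"uchle and Lazarsfeld \cite{EKL}.

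\smallskip
Below we choose a large integer $N$. A \emph{constant} is a positive number which does not depend on $N$.

\subsection{An almost invariant polarization}

\begin{lemma}\label{le:A}
There is an integer constant $C$ such that, for infinitely many $N$, there are nef classes $T$ and $A$ with the following properties, where $\Theta=K+T$.
\begin{enumerate}
\item[(a)] $A\leq\Theta$, and every nef class $B\leq\Theta$ satisfies $B\leq CA$.
\item[(b)] $f^{j*}A\leq CA$ for $|j|\leq N$.
\item[(c)] $A^d\geq1/2$ and $\eps(A)\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an ample line bundle $H$ and put $S_N=\sum_{|n|\leq N}f^{n*}H$. By \eqref{eq:siu}, $S_N^d$ grows at most polynomially. So $S_{2N}^d/S_N^d$ is bounded for infinitely many $N$. For these $N$, \eqref{eq:siu} gives $S_{2N}\leq C_0S_N$ with an integer constant $C_0$. Thus $S=S_N$ satisfies $f^{j*}S\leq C_0S$ for $|j|\leq N$.

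Let $t_0=\inf\{t\geq0:\vol(K+tS)\geq1\}$. This is positive, because $K$ is not big. Choose a rational $t\in(2t_0,3t_0)$ and put $T=tS$. Then $\vol\Theta\geq1$, and $K+T/2$ is big. By Fujita approximation there is a nef class $A\leq\Theta$ with $A^d\geq\vol(\Theta)/2$.

If $B\leq\Theta$ is nef, then
\[
d\,B\cdot A^{d-1}\leq(A+B)^d\leq2^d\vol\Theta\leq2^{d+1}A^d .
\]
Together with \eqref{eq:siu}, this gives (a). For $|j|\leq N$ we have
\[
f^{j*}A\leq K+C_0T\leq2C_0\Theta,
\]
the second inequality because $K+T/2$ is big. So (a) gives (b).

Suppose $\eps(A)\geq40d$ and put $B=A/20$. If $K+B$ is not pseudo-effective, it is negative on a covering family of curves $Z$ \cite{BDPP}. By Miyaoka and Mori \cite{MM}, a very general point then lies on a rational curve of $B$-degree at most $2d(B\cdot Z)/(-K\cdot Z)<2d$. This contradicts $\eps(B)\geq2d$. So $K+B$ is pseudo-effective, and $\vol(K+2B)\geq B^d\geq(2d)^d$. But
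\[
K+2B\leq K+\Theta/10=\tfrac{11}{10}\bigl(K+\tfrac t{11}S\bigr).
\]
Hence $\vol(K+\frac t{11}S)\geq1$, although $t/11<t_0$. This contradiction proves (c).
\end{proof}

The next lemma uses the principle that a small Seshadri constant produces a fibration, due to Nakamaye \cite{Na} and to Hwang and Keum \cite{HK}.

\begin{lemma}\label{le:thick}
The numbers $A^d$ and $\eps(A)$ are bounded above and below by constants.
\end{lemma}

\begin{proof}
A \emph{$\tau$-curve} at a generic point $x$ is an irreducible curve $Z\ni x$ over $\UU$ with $A\cdot Z\leq\tau\mult_xZ$. Let $L_\tau\subset\CC(X)$ be the field of functions which are constant on all $\tau$-curves. It is algebraically closed in $\CC(X)$, and it is proper if $\tau>\eps(A)$.

Pseudo-effective classes are nonnegative on curves through generic points. So, by (b), $f^{\pm1}$ maps $\tau$-curves to $C\tau$-curves. Hence $L_\tau$ is $f$-invariant whenever $L_\tau=L_{C\tau}$. Consider the decreasing fields $L_{2C^i\eps(A)}$, $0\leq i\leq d$. If the last one is not $\CC$, two consecutive ones coincide. This gives an invariant subfield of intermediate transcendence degree, which is excluded. So $L_\tau=\CC$ for $\tau=2C^d\eps(A)$. We show that $A^d\leq(d\tau)^d$. In view of (c), this proves the lemma.

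A \emph{chain} is a sequence of generic points $x=x_0,\dots,x_r=y$ together with $\tau$-curves $Z_i$ at $x_i$, where $x_{i+1}$ is a generic point of $Z_i$ over all the preceding data. Let $V$ be the locus of $y$ over $\ol{\CC(x)}$. If some $\tau$-curve at $y$ is not contained in $V$, one more step increases $\dim V$. So there is a chain with $r\leq d$ for which $V$ contains all $\tau$-curves at $y$. The same then holds at every point of $V$ which is generic in $V$ over $\ol{\CC(x)}$.

Take any $\CC$-isomorphism $\ol{\CC(x)}\to\ol{\CC(y)}$ sending $x$ to $y$. Extend it to $\UU$ so that the image of the chain is independent of $x$ over $y$. All points of the new chain are generic in $V$ over $\ol{\CC(x)}$. So the image of $V$ is contained in $V$, and it equals $V$ by dimension. Since the isomorphism was arbitrary, $V$ is defined over $\CC(y)$. Its Chow coordinates are therefore the values at $y$ of rational functions. These functions are constant on $V$, hence on all $\tau$-curves at $y$, so they lie in $L_\tau=\CC$. Thus $V$ is defined over $\CC$. This means that $y$ is a generic point of $X$ over $\CC(x)$.

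For large divisible $k$, there is a nonzero section $\sigma$ of $kA$, defined over $\CC(x)$, with $\mult_x\sigma\geq k(A^d)^{1/d}-o(k)$. By (D), its derivatives of order less than $\mult_{x_i}\sigma-k\tau$ have multiplicity greater than $k\tau$ at $x_i$. So they vanish on $Z_i$. By (D) again,
\[
\mult_{x_{i+1}}\sigma\geq\mult_{x_i}\sigma-k\tau .
\]
Since $\sigma(y)\neq0$, we get $(A^d)^{1/d}\leq d\tau$.
\end{proof}

\subsection{Two estimates on multiplicities}
Write $A\boxplus A$ for the sum of the two pullbacks of $A$ to $X\times X$, and put $C_1=C+1$. The first estimate follows the pattern of the zero estimates of transcendence theory \cite{Ph}.

\begin{lemma}\label{le:zero}
Let $(F,B)$ be $(f,A)$ or $(f\times f,A\boxplus A)$. For each rational $\eta>0$ there is an integer $J(\eta)$, independent of $N$, with the following property. If $N\geq J(\eta)$ and $z$ is generic, then no nonzero section of any $kB$ over $\UU$ has multiplicity at least $\eta k$ at all the points $F^jz$, $0\leq j\leq J(\eta)$.
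\end{lemma}

\begin{proof}
Let $e$ be $d$ or $2d$ accordingly. The number $B^e$ is bounded above by a constant, and $\eps(B)\geq\eps(A)$. Suppose that $\sigma$ is a nonzero section with multiplicity at least $\eta k$ at $F^jz$ for $0\leq j\leq(e+1)R$, where $(e+1)R\leq N$. We must bound $R$. Replacing $\sigma$ by a power, we may assume that $k$ is very divisible. Put $\kappa=\eta k/(e+1)$. For $1\leq i\leq e+1$ let
\[
\Sigma_i=\{y\text{ generic}:\ \mult_{F^jy}\sigma\geq i\kappa\ \text{ for }0\leq j\leq iR\}.
\]
These sets decrease and contain $z$, and their closures have dimension less than $e$. So $\dim\ol{\Sigma_i}=\dim\ol{\Sigma_{i+1}}=e-q$ for some $i\leq e$ and some $q\geq1$.

Let $V$ be a component of $\ol{\Sigma_{i+1}}$ of dimension $e-q$. For $0\leq l\leq R$ we have $F^l\Sigma_{i+1}\subset\Sigma_i$. So the varieties $V_l=F^lV$ are components of $\ol{\Sigma_i}$. They are distinct, by (A) applied to the iterates of $F$.

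By (D), $\Sigma_i$ is the set of generic common zeros of the sections $F^{j*}\sigma'$, where $0\leq j\leq iR$ and $\sigma'$ is a derivative of $\sigma$ of order less than $i\kappa$. Each of these sections has multiplicity at least $\kappa$ along every $V_l$. By (b), the class $C_1B-F^{j*}B$ is big. Multiply $F^{j*}\sigma'$ by a nonzero section of $k(C_1B-F^{j*}B)$ defined over $\CC$; such a section vanishes at no generic point. We obtain a linear system in $|kC_1B|$. The $V_l$ are components of its base locus, and its members have multiplicity at least $\kappa$ along them.

Intersect $q$ general members in turn, keeping at each step only the components which contain some $V_l$. Since $B$ is nef, this gives
\[
\kappa^q\sum_{l=0}^RB^{e-q}\cdot V_l\leq(kC_1)^qB^e .
\]
By (S), $(R+1)\,\eps(B)^{e-q}\leq\bigl(C_1(e+1)/\eta\bigr)^qB^e$. This bounds $R$.
\end{proof}

\begin{lemma}\label{le:tensor}
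There is a constant $C_2$ with the following property. Let $Y$ be a model on which $A$ and $T$ are defined, and let $D$ be a line bundle on $Y$ with $D\leq bA$, where $b\geq1$ is an integer. Suppose that a nonzero section of $\Omega_Y^{\otimes m}\otimes D$ over $\UU$ vanishes to order at least $\mu>dm$ at finitely many generic points. Then, for some $l$, a nonzero section of $lC_2(m+b)A$ vanishes to order at least $l(\mu-dm)$ at these points.
\end{lemma}

\begin{proof}
Let $\widehat Y$ be the blow-up of the points, with exceptional divisor $E$. The section embeds the line bundle $\mu E-D$ in $\Omega_{\widehat Y}^{\otimes m}$.

We use the theorem of Campana and P\u aun \cite{CP}: if $(\widehat Y,\Delta)$ is log smooth and log canonical and $K_{\widehat Y}+\Delta$ is pseudo-effective, then every quotient of the orbifold cotangent bundle has pseudo-effective determinant. That bundle contains the pullback of $\Omega_{\widehat Y}$. Hence $\det\mathcal F\leq K_{\widehat Y}+\Delta$ for every subsheaf $\mathcal F\subset\Omega_{\widehat Y}$. Take $\Delta$ to be a general $\QQ$-divisor in the class of $T$ plus a small ample class, and pass to the limit. We find that, for every movable curve class $\alpha$, the maximal $\alpha$-slope of $\Omega_{\widehat Y}$ is at most $(K_{\widehat Y}+T)\cdot\alpha$.

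Maximal slopes add under tensor products \cite{GKP}. So, by \cite{BDPP},
\[
\mu E-D\leq m(K_{\widehat Y}+T)=m(K_Y+T)+m(d-1)E .
\]
Therefore $2(m+b)(K_Y+T)-(\mu-dm)E$ is big. For some $l$ we get a section of $2l(m+b)(K_Y+T)$ with the required multiplicities. The fixed part of the complete linear system is defined over $\CC$, so it misses the generic points. The moving part is nef on a higher model, so by (a) it is at most $2Cl(m+b)A$. Taking a power and multiplying by a section defined over $\CC$, we get the assertion with $C_2=2C+1$.
\end{proof}

\subsection{End of the proof}
Let $Y$ be a model on which $A$ and $T$ are defined. The integer $k$ will be large and divisible, and is chosen after $N$.

\medskip\noindent\emph{Step 1: sections vanishing along the graphs.}
By (S), a nonzero section of $lA$ has multiplicity at most $lA^d/\eps(A)^{d-1}$ at a generic point. By Lemmas \ref{le:thick} and \ref{le:tensor}, there is therefore a constant $C_3$ such that, for $m\leq k$, nonzero sections of $\mathrm{Sym}^m\Omega_Y\otimes2kA$ vanish to order less than $C_3k$ at a generic point. Hence, for rational $c\in(0,1)$,
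\[
\sum_{m<ck}h^0(\mathrm{Sym}^m\Omega_Y\otimes2kA)\leq(ck)^d(C_3k)^d .
\]
The left side bounds the number of conditions for a section of $k(A\boxplus A)$ to vanish to order $ck$ along the diagonal of $Y\times Y$. Since $A^d\geq1/2$, there are constants $c$ and $c_1$ such that the space of these sections has dimension at least $c_1k^{2d}$.

Put $W=H^0(Y\times Y,kC_1(A\boxplus A))$. Its dimension $w$ is at most $C_4k^{2d}$, for a constant $C_4$. Pull back the sections just found by $\mathrm{id}\times f^{-n}$, and multiply them by a fixed section, using (b). For $0\leq n\leq N$ we obtain a subspace $W_n\subset W$ of dimension at least $c_1k^{2d}$, whose elements vanish to order at least $ck$ along the graph of $f^n$.

\medskip\noindent\emph{Step 2: a determinant.}
We use an interpolation determinant, in the manner of Laurent \cite{Lau}. Fix a rational constant $\eta\in(0,c)$ with
\begin{equation}\label{eq:eta}
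(c-\eta)c_1-dC_4\eta\geq cc_1/2 .
\end{equation}
Put $J=J(\eta/C_1)$ and assume $N\geq J$. Fix a generic point $x$, and a model $Y'$ on which $f^0,\dots,f^J$ become morphisms $f_j:Y'\to Y$. Let $\mathcal P$ be the vector bundle on $Y'_\UU$ whose fiber at $y$ is the direct sum, over $0\leq j\leq J$, of the spaces of jets of order less than $\eta k$ of $kC_1(A\boxplus A)$ at $(f^jx,f_jy)$. Taking jets gives a map
\[
\Psi:W\otimes\mathcal O_{Y'_\UU}\longrightarrow\mathcal P .
\]
If $y$ is generic over $\CC(x)$, then $(x,y)$ is generic, and $\Psi$ is injective at $y$ by Lemma \ref{le:zero}. So $\bigwedge^w\Psi$ is a nonzero section of $\bigwedge^w\mathcal P\subset\mathcal P^{\otimes w}$.

At $y=f^nx$, all the points $(f^jx,f_jy)$ lie on the graph of $f^n$. So $\Psi(\sigma)$ vanishes to order at least $(c-\eta)k$ at $f^nx$ for every $\sigma\in W_n$. Hence $\bigwedge^w\Psi$ vanishes to order at least
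\[
\mu=(c-\eta)c_1k^{2d+1}
\]
at each of the points $x,fx,\dots,f^Nx$.

The bundle $\mathcal P$ has a filtration by subbundles with quotients of the form $f_j^*(\mathrm{Sym}^i\Omega_Y\otimes kC_1A)$, where $i<\eta k$. This induces a filtration of $\mathcal P^{\otimes w}$. Project our section to the quotient of the smallest step which contains it; orders of vanishing do not decrease. The sheaf $f_j^*\mathrm{Sym}^i\Omega_Y$ embeds in $\Omega_{Y'}^{\otimes i}$. So we obtain a nonzero section of $\Omega_{Y'}^{\otimes m}\otimes D$, vanishing to order at least $\mu$ at the same points, with
\[
m\leq C_4\eta k^{2d+1},\qquad D\leq CC_1C_4k^{2d+1}A .
\]
By \eqref{eq:eta}, $\mu-dm\geq cc_1k^{2d+1}/2$. Lemma \ref{le:tensor} now gives a nonzero section of some $lA$ with multiplicity at least $\eta'l$ at $x,\dots,f^Nx$, where $\eta'$ is a rational constant. For $N\geq J(\eta')$ this contradicts Lemma \ref{le:zero}. \qed

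\section{Proof of Theorem \ref{th:4}}\label{sec:5}

\subsection{Basic settings}
We work in a saturated differentially closed field containing $\ol M$, with the terminology of \cite{Pi}. Angle brackets denote generated differential fields. Elements of $\tG$ commute with $\delta$, so they are elementary maps. All types of tuples from $\ol M$ over $\ol K$ have finite rank. Methods of this kind, for difference fields, were brought to algebraic dynamics by Chatzidakis and Hrushovski \cite{CH}. We use the following results.

\begin{itemize}
\item[(M1)] Suppose that $c\notin\ol K$ has finite rank and is algebraic over $\ol K\langle c'\rangle$ for every $c'\in\ol K\langle c\rangle\setminus\ol K$. Then its type is almost internal to a non locally modular minimal type, or $c$ is interalgebraic over $\ol K$ with a tuple of realizations of a locally modular minimal type over $\ol K$ \cite[Proposition 2.3]{MoP}.

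\item[(M2)] A minimal type over $\ol K$ which is not locally modular is nonorthogonal to the constants. A locally modular one is trivial, or is nonorthogonal to the Manin kernel $A^\sharp$ of a simple abelian variety $A$ over $\ol K$ which does not descend to the constants. This is the trichotomy of Hrushovski and Sokolovi\'c \cite{HS}; see also \cite{LSM,MaP}.

\item[(M3)] For such $A$, the group $A^\sharp$ is the Kolchin closure of the torsion of $A$. It is strongly minimal. A tuple $y\in(A^\sharp)^m$ is dependent over an algebraically closed differential field $F$ of definition of $A$ if and only if $r(y)\in A(F)$ for some nonzero homomorphism $r:A^m\to A$. Manin kernels of nonisogenous varieties are orthogonal \cite{HS}.

\item[(M4)] Over an algebraically closed base, pairwise independent realizations of trivial minimal types are independent \cite[Section 2.5]{Pi}.

\item[(M5)] If the type of $b$ over $\ol K$ is nonorthogonal to the constants, then $\ol K\langle b\rangle\setminus\ol K$ contains an element whose type is internal to the constants. A type over $\ol K$ which is internal and weakly orthogonal to the constants has a binding group defined over $\ol K$, whose identity component acts transitively on its realizations \cite[Section 7.4]{Pi}.
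\end{itemize}

Assume that $M/K$ has no tame function for any finite index subgroup. We must show that $M/K$ is toral.

Let $\varphi\in M\setminus K$ be fixed by $u$, and let $I$ be the algebraic closure of $K\langle\varphi\rangle$. All the $\delta^j\varphi$ are fixed by $u$. So, by (H1),
\begin{equation}\label{eq:I}
\sup_nh(u^n\psi)<\infty\qquad\text{for every }\psi\in I .
\end{equation}
Choose a tuple $c$ from $I$ for which $\ol K\langle c\rangle/\ol K$ has the least positive transcendence degree. Then (M1) applies to $c$. In the second alternative of (M1), replace $c$ by one of the realizations. By (M2) there are three cases.

\subsection{Trivial types}
Suppose that $c$ has a trivial minimal type, and let $F\subset I$ be the algebraic closure of $\ol K\langle c\rangle$. By minimality and (M4), the distinct fields among the $gF$, $g\in\tG$, are independent over $\ol K$. They all lie in $\ol M$, so there are only finitely many. Hence a finite index subgroup preserves $F$. By \eqref{eq:I}, every element of $F$ is tame for this subgroup. This contradicts our assumption.

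\subsection{Types nonorthogonal to the constants}
Let $M_1$ be the field of elements of $M\ol K$ whose type over $\ol K$ is internal to the constants. It is stable under $\delta$ and $\tG$, and $M_1\neq\ol K$ by (M5). Its constants are those of $\ol K$. So the type of a generating tuple of $M_1$ is weakly orthogonal to the constants.

The connected binding group of this type has finite rank. By Weil's theorem it is Zariski dense in a connected algebraic group $H$ over $\ol K$, which acts birationally and faithfully on a model $W$ of $M_1$. By (M5) there is a dense orbit, so we may take $W$ homogeneous. The subgroup $H\subset\Bir(W)$ is determined by the differential extension $M_1/\ol K$. Hence $\tG$ normalizes it, acting by semilinear automorphisms.

Choose a characteristic series
\[
H=H_0\supset H_1\supset\dots\supset H_s=1
\]
of connected subgroups in which each quotient is an abelian variety, a semisimple group, a torus or a vector group. Let $i$ be the largest index for which $H_i$ is transitive on $W$. Then $W'=W/H_{i+1}$ is a homogeneous space of positive dimension under $Q=H_i/H_{i+1}$, and its function field is $\tG$-stable. Fix $w_0\in W'$. Each $g\in\tG$ acts on $W'$ by a map
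\[
qw_0\longmapsto\alpha_g(q)\,q_gw_0,
\]
where $q_g\in Q$ and $\alpha_g$ is a semilinear automorphism of $Q$.

Suppose that $Q$ is semisimple or a vector group. Then $Q$ is defined over $\QQ$, and its automorphisms form an algebraic group. So the maps $q\mapsto\alpha_g(q)q_g$ have bounded degree. By (H2) and (H4), the functions on $W'$ are tame, which is excluded.

Thus $W'$ is a torsor under a nonzero abelian variety or torus. In the first case $M\ol K$ has a nonzero Albanese variety. In the second, the characters of the torus give a nonzero finitely generated $\tG$-stable subgroup of $(M\ol K)^*/\ol K^*$. In both cases $M/K$ is toral.

\subsection{Manin kernels}
Suppose finally that the type of $c$ is nonorthogonal to $A^\sharp$. Then a finite tuple of independent realizations of this type forks over $\ol K$ with a generic point of some $(A^\sharp)^m$ \cite[Lemma 1.4.3.1]{Pi}. By (M3), there is a point $y\in A^\sharp\setminus A(\ol K)$ which is algebraic over the compositum of $n$ independent copies of $M/K$, for some $n$.

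Take $n$ minimal. Identify the last copy with $M$, and let $K'$ be the compositum of $K$ and the other copies. The group $\Gamma$ acts diagonally on $MK'$, commuting with $\delta$. The point $y$ is algebraic over $MK'$ but not over $K'$.

For each simple abelian variety $B$ over $\ol{K'}$ which does not descend to the constants, put
\[
V(B)=\bigl(B^\sharp(\ol{MK'})/B^\sharp(\ol{K'})\bigr)\otimes\QQ .
\]
The extension $MK'/K'$ has finite transcendence degree. So, by (M3), each $V(B)$ is finite dimensional, and $V(B)=0$ outside finitely many isogeny classes. Hence the absolute Galois group of $M\ol{K'}$ acts on the family of spaces $V(B)$ with an open kernel. Let $M'$ be the fixed field of this kernel. The extensions of elements of $\Gamma$ permute the $V(B)$, so they preserve $M'$.

Every conjugate of $y$ over $M'$ differs from $y$ by a point of $A(\ol{K'})$. The sum of these conjugates is therefore a point of $A(M')$ outside $A(\ol{K'})$. So $M'/\ol{K'}$ has a nonzero Albanese variety, and $MK'/K'$ is toral. By Lemma \ref{le:desc1}, $M/K$ is toral. \qed

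\end{document}
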